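\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathabx}
\usepackage[letterpaper]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\bP}{\mathbf P}
\newcommand{\hp}{\widehat\pi}
\newcommand{\cp}{\widecheck\pi}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}

\begin{document}

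\title{Low-temperature Ising measures with random boundary conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the Ising model on a cube in $\Z^d$ below the critical temperature, with boundary spins chosen by independent fair coin tosses. A prediction going back to van Enter and to Newman and Stein says that, as the cube grows, the Gibbs measure does not converge but jumps at random between the plus and minus phases. This has been proved only at very low temperatures, and only when $d=2$ or when the coupling to the boundary is weakened.

We prove the prediction in every dimension $d\ge2$ at every temperature below the critical one, and we determine all the limit states. Almost surely they are the two pure phases if $d\ge4$, and all mixtures of these two phases if $d=2,3$. Interface states never occur, and the Newman--Stein metastate gives weight $\frac12$ to each pure phase. The main step is to establish Gheissari and Sinclair's ``weak spatial mixing within a phase'' in the presence of a disordered boundary. No cluster expansion is used.
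\end{abstract}

\maketitle

\section{Introduction}

In a disordered spin system one rarely knows which boundary conditions select which pure states. If the boundary condition is chosen without this knowledge, the finite-volume Gibbs measures may fail to converge, visiting different states as the volume grows. Newman and Stein~\cite{NS92} called this \emph{chaotic size dependence}, and they described it through the \emph{metastate}~\cite{NS97}, the limiting distribution of the finite-volume measures.

The basic test case is the Ising ferromagnet with independent, symmetric boundary spins~\cite{vE90,NS92}. On a cube of side~$n$, these spins should favor one phase by a free energy of order $n^{(d-1)/2}$, while an interface should cost order $n^{d-1}$. A typical cube should therefore be filled by a single phase with a random sign. The difficulty is that the boundary is a perturbation of order $n^{d-1}$, as large as the cost of an interface, and it is arbitrarily unfavorable to either phase on rare patches. Previous proofs control it by contour expansions. They require a very low temperature, and in $d\ge3$ they also require weakened boundary bonds (see Section~\ref{sub:related}).

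In this paper we remove both restrictions. For a finite $V\subset\Z^d$ and $\xi\in\{\pm1\}^{\Z^d}$, the Ising measure at inverse temperature $\beta$ is
\[
\pi_V^\xi(\sigma)\ \propto\ \exp\Big(\beta\sum_{x\sim y,\ \{x,y\}\cap V\neq\emptyset}\sigma_x\sigma_y\Big),\qquad \sigma=\xi\text{ off }V .
\]
For $\beta>\beta_c(d)$, the all-plus and all-minus boundary conditions give distinct limits $\pi^+$ and $\pi^-$ as $V\uparrow\Z^d$. Let $\Lambda_n=[-n,n]^d\cap\Z^d$ and $\pi_n^\xi=\pi_{\Lambda_n}^\xi$. Under $\PP$, the spins $(\xi_y)_{y\in\Z^d}$ are independent and uniform on $\{\pm1\}$.

\begin{theorem}\label{thm:main}
Let $d\ge2$ and $\beta>\beta_c(d)$, and fix integers $1\le n_1<n_2<\cdots$. Almost surely, the set of weak limit points of $(\pi^\xi_{n_k})_{k\ge1}$ is
\begin{itemize}
\item $\{\pi^+,\pi^-\}$, if $\sum_k n_k^{-(d-1)/2}<\infty$;
\item $\{\alpha\pi^++(1-\alpha)\pi^-:0\le\alpha\le1\}$, if $\sum_k n_k^{-(d-1)/2}=\infty$.
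\end{itemize}
Moreover, $\frac1n\sum_{k\le n}\delta_{\pi_k^\xi}\to\frac12\delta_{\pi^+}+\frac12\delta_{\pi^-}$ weakly, almost surely.
\end{theorem}

Along the full sequence of cubes, the first case occurs for $d\ge4$ and the second for $d=2,3$.

\subsection{Proof approach}
Gheissari and Sinclair~\cite{GS} studied low-temperature Glauber dynamics on the torus by conditioning the Ising measure on the sign of its magnetization. They showed that each conditioned measure looks locally like a pure phase, a property they named \emph{weak spatial mixing (WSM) within a phase}. Their proof lifts a mixing property of the random-cluster model to the spins by coarse graining. We use this idea in place of the contour expansions.

Let $\hp=\hp_n^\xi$ and $\cp=\cp_n^\xi$ be $\pi_n^\xi$ conditioned on $\sum_{x\in\Lambda_n}\sigma_x$ being positive and negative, respectively. Since $|\Lambda_n|$ is odd, we may write
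\begin{equation}\label{eq:mixture}
\pi_n^\xi=\alpha_n\hp+(1-\alpha_n)\cp,\qquad F_n(\xi):=\log\frac{\alpha_n}{1-\alpha_n}.
\end{equation}
Theorem~\ref{thm:main} follows from one result on the components of this mixture and one on its weights. We write $\|\cdot\|_U$ for the total variation distance between marginals on $U$.

\begin{theorem}[WSM within a phase]\label{thm:wsm}
Let $d\ge2$ and $\beta>\beta_c(d)$. There is $c>0$ such that for all large $n$, with $\PP$-probability at least $1-e^{-cn^{d-1}}$,
\[
\|\hp-\pi^+\|_{\Lambda_{cn}}\le e^{-n^c}\qquad\text{and}\qquad\|\cp-\pi^-\|_{\Lambda_{cn}}\le e^{-n^c}.
\]
\end{theorem}

\begin{theorem}\label{thm:local}
Let $d\ge2$ and $\beta>\beta_c(d)$. For all reals $a<a'$ there are $c,C>0$ such that for all large $n$,
\[
c\,n^{-(d-1)/2}\le\PP(a\le F_n\le a')\le C\,n^{-(d-1)/2}.
\]
\end{theorem}

The argument of~\cite{GS} does not apply directly to Theorem~\ref{thm:wsm}. A mixed boundary condition forces the random-cluster measure to disconnect the plus boundary spins from the minus ones. This event has probability $e^{-\Theta(n^{d-1})}$, and for some $\xi$ it does create an interface. We show that a random wall is \emph{neutral}: either phase can be placed against it at an arbitrarily small cost per unit area. The reason is that the log-partition function is supermodular in the external field, so no pattern of phases along the wall does better on average than a constant one. Neutrality excludes macroscopic interfaces. An iteration over scales then excludes smaller droplets, in the bulk and at most points of the wall.

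For Theorem~\ref{thm:local} we use that $F_n$ is increasing in $\xi$. The estimates at the wall show that a positive fraction of the boundary spins have an influence on $F_n$ that is bounded below, and this gives the upper bound. For the lower bound, isoperimetry on the discrete cube brings $F_n$ within a bounded distance of $a$. We then move it into $[a,a']$ by flipping spins at the centers of large plus patches, whose influence is small because of wetting.

\subsection{Biased boundary conditions}
The same estimates show that an arbitrarily small bias removes the size dependence.

\begin{corollary}\label{cor:bias}
Let $d\ge2$ and $\beta>\beta_c(d)$. If the $\xi_y$ are independent and equal $+1$ with probability $r>\frac12$, then $\pi_n^\xi\to\pi^+$ almost surely.
\end{corollary}

\subsection{Possible extensions}
Theorem~\ref{thm:local} is sharp only up to constants; we do not prove a central or local limit theorem for $F_n$. The same questions can be asked for the Potts model, where the monotonicity and supermodularity used here are not available.

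\subsection{Related work}\label{sub:related}
The closest results are the following two. Van Enter, Medve\v{d} and Neto\v{c}n\'y~\cite{EMN} considered large $\beta$ and boundary bonds that are sufficiently weak compared with the bulk bonds. They proved that $\pi^\pm$ are the only limit points along all cubes for $d\ge4$, and along sparse sequences for $d=2,3$. Van Enter, Neto\v{c}n\'y and Schaap~\cite{ENS} treated boundary bonds of full strength for $d=2$, large $\beta$ and sparse sequences, using a multiscale expansion. The plan of combining an upper bound as in Theorem~\ref{thm:local} with the Borel--Cantelli lemma comes from these papers; see~\cite{EEL} for a survey. To our knowledge, the problem with bonds of full strength was open in $d\ge3$ even for large $\beta$, and in $d=2$ outside the perturbative regime. We also know of no earlier proof at positive temperature that every mixture is a limit point.

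Our equilibrium inputs are the coarse graining of Pisztora~\cite{Pis}, completed by~\cite{Bod05,Bod06,CM}, and the random-cluster mixing theorem of Duminil-Copin, Goswami and Raoufi~\cite{DGR}. Several techniques are also borrowed. Cutting along a section that meets few defects is standard in work on the Wulff construction~\cite{Bod99,CP}. Our decoupling lemma is of the kind proved in~\cite{Ale,CP}. The iteration over scales imitates De Giorgi's density estimate for minimal surfaces. Symmetry and concentration of the disorder are combined, in a different way, by Ding and Zhuang~\cite{DZ}. The wetting statement that we need is due to Fr\"ohlich and Pfister~\cite{FP}.

\medskip\noindent{\bf Outline of paper.}
Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:limit} deduces all the results above from a stronger form of Theorem~\ref{thm:wsm}, which is proved in Section~\ref{sec:wsm}. Two lemmas of a standard type are proved in Appendix~\ref{app}.

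\section{Preliminaries and notation}\label{sec:prelim}

\subsection{Underlying geometry}
Distances and diameters are measured in $\ell_\infty$, and $\Lambda_r=[-r,r]^d\cap\Z^d$ for real $r$. A \emph{rectangle} is a product of integer intervals. The outer vertex boundary $\partial V$ of a rectangle consists of $2d$ \emph{faces}, and each $y\in\partial V$ has a unique neighbor $y^*\in V$. For $x\in\Lambda_n$ we put
\[
U_r(x)=\Lambda_n\cap(x+\Lambda_r).
\]

\subsection{The Ising model and monotonicity}
We write $\mu[f]$ for expectations, and $m=\pi^+[\sigma_0]>0$. For a finite set $U$ let
\[
M(U)=\sum_{x\in U}\sigma_x,\qquad S(U)=\frac{m|U|-M(U)}{2m}.
\]
Thus $S(U)$ estimates the volume occupied by the minus phase in $U$.

Ising measures with arbitrary external fields satisfy the FKG inequality, and they increase with the boundary condition in the stochastic order $\preceq$. In particular $\cp\preceq\pi_n^\xi\preceq\hp$. If $\mu\preceq\nu$, a monotone coupling gives
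\begin{equation}\label{eq:tv}
\|\mu-\nu\|_U\le\sum_{x\in U}\big(\nu[\sigma_x]-\mu[\sigma_x]\big).
\end{equation}
The conditional mean of $\sigma_x$ given the other spins, with a field $t\in[0,1]$ at $x$, is $g_x=\tanh(t+\beta\sum_{w\sim x}\sigma_w)$. There is $c_*=c_*(d,\beta)\in(0,1)$ such that $g_x-c_*\sigma_z$ is increasing for every $z\sim x$. So $\mu\preceq\nu$ also implies
\begin{equation}\label{eq:propagate}
\nu[g_x]-\mu[g_x]\ge c_*\big(\nu[\sigma_z]-\mu[\sigma_z]\big).
\end{equation}

The next lemma says that a plus wall is completely wet. Appendix~\ref{app} contains a proof.

\begin{lemma}[\cite{FP}]\label{lem:wet}
Put plus spins on the bottom face of $[-R,R]^{d-1}\times[1,R]$. Let $w_R$ be the difference between the means of the spin at $(0,\dots,0,1)$ when the other faces are all plus and when they are all minus. Then $w_R\to0$ as $R\to\infty$.
\end{lemma}

\subsection{Functions of the boundary spins}
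For $f:\{\pm1\}^N\to\mathbb R$, let $\nabla_yf$ be the value of $f$ with $\xi_y=+1$ minus its value with $\xi_y=-1$. McDiarmid's inequality states that, under any product measure, if $|\nabla_yf|\le b$ for all $y$ then $f$ exceeds its mean by $u>0$ with probability at most $e^{-2u^2/(Nb^2)}$. Harper's inequality~\cite{Har} implies that if $A\subset\{\pm1\}^N$ has uniform measure in $[\frac14,\frac34]$, then the points outside $A$ with a neighbor in $A$ have measure at least $c/\sqrt N$, for an absolute constant $c>0$.

\subsection{Notational conventions}
We fix $d\ge2$ and $\beta>\beta_c(d)$. The constants $c,C>0$ may change between occurrences. They may depend on parameters fixed in the statement being proved, except that a constant multiplying an expression in one of the small parameters $\delta,\eta,a,v,\eps$ depends only on $d$ and $\beta$. The lengths $n,L,K,\ell$ are taken large after all such parameters have been fixed.

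\section{Limit states given WSM within a phase}\label{sec:limit}

In this section we assume the following proposition, which adds to Theorem~\ref{thm:wsm} an estimate at the wall. Throughout, $\rho=m/16$.

\begin{proposition}\label{prop:wsm}
There are $c>0$ and $L_0$ such that the following holds for all large $n$. There are events $\cG_n$ and $\cG_{y,L}$, for $y\in\partial\Lambda_n$ and integers $L_0\le L\le\rho n/2$, that depend only on $\xi|_{\partial\Lambda_n}$, are invariant under $\xi\mapsto-\xi$, and satisfy
\begin{equation}\label{eq:Gprob}
\PP(\cG_n^c)\le e^{-cn^{d-1}},\qquad\PP(\cG_{y,L}^c)\le e^{-cL^{d-1}}.
\end{equation}
The event $\cG_{y,L}$ depends only on spins within distance $3L$ of $y$. For every $\xi\in\cG_n$:
\begin{enumerate}
\item $\hp\big(M(\Lambda_n)\le m|\Lambda_n|/2\big)\le e^{-cn^{d-1}}$;
\item $\|\hp-\pi^+\|_{\Lambda_{cn}}\le e^{-n^c}$;
\item if $L_0\le L\le\rho n/2$ and $\xi\in\cG_{y,2^jL}$ for all $j\ge0$ with $2^jL\le\rho n/2$, then the set $U=U_L(y^*)$ satisfies $\hp\big(M(U)\le m|U|/2\big)\le e^{-cL^{d-1}}$.
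\end{enumerate}
\end{proposition}

Since $\cp_n^\xi$ is the spin flip of $\hp_n^{-\xi}$, the mirror statements hold for $\cp$. In particular Theorem~\ref{thm:wsm} follows. Item (1) lets us treat $\hp$ as a Gibbs measure in small sets.

\begin{observation}\label{obs:gibbs}
Suppose that item (1) holds, and let $U\subset\Lambda_n$ have $|U|\le m|\Lambda_n|/4$. Except with $\hp$-probability $e^{-cn^{d-1}}$, the spins $\zeta$ off $U$ are such that the conditional law of $\sigma|_U$ under $\hp$ is $\pi_U^\zeta$.
\end{observation}

Indeed, $M(\Lambda_n)>m|\Lambda_n|/2$ implies $M(\Lambda_n\setminus U)>|U|$, and then the conditioning places no constraint on $\sigma|_U$.

\subsection{The influence of a single boundary spin}
Write $F=F_n$ and $N=|\partial\Lambda_n|$, and let $\gamma_x=\hp[\sigma_x]-\cp[\sigma_x]\ge0$. Flipping $\xi_y$ multiplies the weight of $\sigma$ by $e^{-2\beta\xi_y\sigma_{y^*}}$, so
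\[
\nabla_yF(\xi)=-\xi_y\log\frac{\cosh2\beta-\xi_y\,\hp[\sigma_{y^*}]\sinh2\beta}{\cosh2\beta-\xi_y\,\cp[\sigma_{y^*}]\sinh2\beta}.
\]
Together with spin-flip symmetry this gives
\begin{equation}\label{eq:F}
F(-\xi)=-F(\xi),\qquad0\le\nabla_yF\le4\beta,\qquad c\gamma_{y^*}\le\nabla_yF\le C\gamma_{y^*}.
\end{equation}

\begin{lemma}\label{lem:influence}
For every $\theta>0$ there is $b>0$ such that, with probability $1-O(1/N)$, at least $bN$ sites $y\in\partial\Lambda_n$ satisfy $\xi_y=-1$ and $b\le\nabla_yF(\xi)\le\theta$.
\end{lemma}

\begin{proof}
Fix an integer $R$. Call $y$ \emph{marked} if its face contains the $(d-1)$-dimensional cube of radius $R$ centered at $y$, and $y$ is the only minus site of that cube. All but $O(n^{d-2})$ sites are marked with probability $q=2^{-(2R+1)^{d-1}}$.

Let $\xi\in\cG_n$ and let $y$ be marked. Apply Observation~\ref{obs:gibbs} and its mirror image to the rectangle of height $R$ standing on the cube. By monotonicity, $\gamma_{y^*}$ is at most $o(1)$ plus the difference considered in Lemma~\ref{lem:wet}, computed with a minus spin at $y$. Changing that spin multiplies the odds of $\sigma_{y^*}=+1$ by $e^{-4\beta}$, which is an $e^{4\beta}$-Lipschitz map of the mean. Hence $\gamma_{y^*}\le e^{4\beta}w_R+o(1)$. By \eqref{eq:F} and Lemma~\ref{lem:wet}, we can fix $R$ so that $\nabla_yF\le\theta$ at all marked sites.

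Next choose $L_1\ge L_0$ with $\sum_{j\ge0}e^{-c(2^jL_1)^{d-1}}\le\min(q/2,m/8)$, where $c$ is as in Proposition~\ref{prop:wsm}. Call $y$ \emph{fine} if $\xi\in\cG_{y,2^jL_1}$ for all $j\ge0$ with $2^jL_1\le\rho n/2$. Suppose that $\xi\in\cG_n$ and $y$ is fine, and let $U=U_{L_1}(y^*)$. Item (3) gives $\hp[M(U)]\ge m|U|/4$ and $\cp[M(U)]\le-m|U|/4$. So $\gamma_z\ge m/2$ for some $z\in U$. Observation~\ref{obs:gibbs} for a single site and \eqref{eq:propagate} show that $\gamma_x\ge c_*\gamma_{x'}-o(1)$ for all neighbors $x,x'\in\Lambda_n$. Following a shortest path from $z$ to $y^*$, we get $\gamma_{y^*}\ge c_*^{dL_1}m/2-o(1)$. By \eqref{eq:F}, $\nabla_yF$ is bounded below by a positive constant.

It remains to count the sites that are both marked and fine. Let $I_y$ be the indicator of this event, so that $\EE\sum_yI_y\ge qN/3$. For $L\ge R$, ignoring the scales above $L$ changes $I_y$ with probability at most $Ce^{-cL}$, and leaves a function of the spins within distance $3L$ of $y$. Therefore $|\mathrm{Cov}(I_y,I_{y'})|\le Ce^{-c|y-y'|}$, and $\sum_yI_y$ has variance $O(N)$. Chebyshev's inequality and \eqref{eq:Gprob} complete the proof.
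\end{proof}

\subsection{Proofs of Theorems~\ref{thm:local} and~\ref{thm:main}}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:local}}]
Let $\mathcal H$ be the event of Lemma~\ref{lem:influence} with $\theta=a'-a$, and let $\mathcal T=\{a\le F\le a'\}$.

For the upper bound, let $g$ be $F-a$ truncated to the interval $[-4\beta,\theta+4\beta]$. Then $g$ is increasing, and $\nabla_yg=\nabla_yF$ on $\mathcal T$. Thus
\[
b^2N\,\PP(\mathcal T\cap\mathcal H)\le\sum_y\EE[\nabla_yg]=2\,\EE\Big[g\sum_y\xi_y\Big]\le2(\theta+4\beta)\sqrt N .
\]
Since $\PP(\mathcal H^c)=O(1/N)$, we get $\PP(\mathcal T)\le C/\sqrt N$.

The upper bound and the symmetry of $F$ imply $\PP(F\ge a)\to\frac12$. For $j\ge0$ let
\[
\cA_j=\{a-4\beta+jb\le F<a\}.
\]
By \eqref{eq:F}, $\cA_0$ contains the outer vertex boundary of $\{F\ge a\}$. Harper's inequality gives $\PP(\cA_0)\ge c/\sqrt N$. Each $\xi\in\cA_j\cap\mathcal H$ has at least $bN$ neighbors in $\cA_{j+1}\cup\mathcal T$, obtained by flipping the sites supplied by Lemma~\ref{lem:influence}. Every configuration has $N$ neighbors, so
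\[
\PP(\cA_j)\le b^{-1}\big(\PP(\cA_{j+1})+\PP(\mathcal T)\big)+O(1/N).
\]
The set $\cA_j$ is empty for $j\ge4\beta/b$. Iterating yields $\PP(\cA_0)\le C\,\PP(\mathcal T)+O(1/N)$, and hence $\PP(\mathcal T)\ge c/\sqrt N$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:main}}]
By \eqref{eq:mixture}, Theorem~\ref{thm:wsm} and the Borel--Cantelli lemma, almost surely
\begin{equation}\label{eq:approx}
\big\|\pi_n^\xi-\alpha_n\pi^+-(1-\alpha_n)\pi^-\big\|_{\Lambda_{cn}}\longrightarrow0 .
\end{equation}
The sets $\partial\Lambda_n$ are disjoint, so the $F_n$ are independent. By Theorem~\ref{thm:local} and symmetry, $\PP(F_n>t)$ and $\PP(F_n<-t)$ tend to $\frac12$ for each $t>0$.

If $\sum_kn_k^{-(d-1)/2}<\infty$, the upper bound in Theorem~\ref{thm:local} shows that $|F_{n_k}|\to\infty$ almost surely. By independence, both signs occur infinitely often. So the limit points of $\alpha_{n_k}$ are $0$ and $1$. If the sum diverges, the lower bound and the second Borel--Cantelli lemma show that $F_{n_k}$ visits every interval with rational endpoints infinitely often. So the limit points of $\alpha_{n_k}$ fill $[0,1]$. In both cases \eqref{eq:approx} gives the claim.

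Finally, by the strong law of large numbers, for every integer $t>0$ the sets $\{n:F_n>t\}$ and $\{n:F_n<-t\}$ almost surely have density $\frac12$. With \eqref{eq:approx}, this proves the last assertion.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary~\ref{cor:bias}}]
Let $\PP_r$ be the biased law. If an event $A$ depends on $k$ spins, the Cauchy--Schwarz inequality gives $\PP_r(A)^2\le\PP(A)(1+(2r-1)^2)^k$. Hence there is $r_0\in(\frac12,1)$ such that \eqref{eq:Gprob} holds under $\PP_r$, with a smaller $c$, for all $r\in[\frac12,r_0]$. For these $r$, \eqref{eq:approx} still holds almost surely, and the proof of Lemma~\ref{lem:influence} applies uniformly with $q=(1-r_0)^{(2R+1)^{d-1}}$. Therefore
\[
\frac{d}{dr}\EE_r[F]=\sum_y\EE_r[\nabla_yF]\ge cN,\qquad\text{and so}\qquad\EE_r[F]\ge c(r-\tfrac12)N .
\]
For $r\in(\frac12,r_0]$, McDiarmid's inequality now shows that $F_n\to\infty$ almost surely, so $\pi_n^\xi\to\pi^+$. Larger $r$ follow by monotonicity.
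\end{proof}

\section{WSM within a phase for random boundary conditions}\label{sec:wsm}

We now prove Proposition~\ref{prop:wsm}. Sections~\ref{sub:rc} and~\ref{sub:cg} set up the random-cluster model and its coarse graining. Section~\ref{sub:neutral} shows that random walls are neutral, and Section~\ref{sub:interface} uses this to exclude interfaces at a given scale. Section~\ref{sub:micro} passes from block magnetizations to single spins. The pieces are assembled in Section~\ref{sub:proof}.

\subsection{The random-cluster representation}\label{sub:rc}
We refer to~\cite{Gri} for the standard facts in this subsection. We use two kinds of domain, each a rectangle $V$ with a boundary set $\Gamma$.
\begin{itemize}
\item A \emph{box} has $\Gamma=\partial V$.
\item A \emph{slab} is, up to lattice symmetries, $V=Q\times\{1,\dots,h\}$ with \emph{base} $\Gamma=Q\times\{0\}$. Its other faces are free. We call $Q\times\{j\}$ \emph{level} $j$.
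\end{itemize}
The edges of the domain are the lattice edges in $V\cup\Gamma$ with an endpoint in $V$. Let $p=1-e^{-2\beta}$. The random-cluster measure gives a set $\omega$ of open edges the weight $(p/(1-p))^{|\omega|}2^{k(\omega)}$, where $k(\omega)$ counts the clusters that avoid $\Gamma$. Let $\bP$ be the law of $\omega$ together with independent uniform signs on those clusters.

Given the edges outside a subgraph, the edges inside it follow a random-cluster measure with a boundary condition, and this measure lies stochastically between the free and the wired one. Each edge is closed with conditional probability at least $1-p$. Adding $j$ wirings to a boundary condition changes probabilities by a factor of at most $2^j$.

For $\xi\in\{\pm1\}^\Gamma$, let $\cD$ be the event that no open path joins two sites of $\Gamma$ with opposite signs. Then
\begin{equation}\label{eq:D}
\bP(\cD)\ge(1-p)^{|\Gamma|}.
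\end{equation}
Let $\bP^\xi=\bP(\,\cdot\mid\cD)$, with the clusters that meet $\Gamma$ taking their sign from $\xi$. This is the Edwards--Sokal coupling: the resulting spins $\sigma$ follow the Ising measure with boundary condition $\xi$ on $\Gamma$. Given $\sigma$, the edges are independent, and each is closed with probability at least $1-p$. We write $\cC^-$ for the set of sites of $V$ connected to a minus site of $\Gamma$.

\begin{lemma}[Cutting]\label{lem:cut}
Let $\mathfrak E$ be a family of edge sets, each of size at most $k$. Let $\cA$ be an event determined by $\sigma$ and by the edges that belong to no member of $\mathfrak E$. Suppose that every configuration in an event $\cE$ can be brought into an event $\cS$ by closing the edges of some member of $\mathfrak E$. Then
\[
\bP^\xi(\cA\cap\cE)\le|\mathfrak E|\,(1-p)^{-k}\,\bP^\xi(\cA\cap\cS).
\]
\end{lemma}

\begin{proof}
For $E\in\mathfrak E$, let $\cS_E$ be the event that closing $E$ produces a configuration in $\cS$. The event $\cA\cap\cS_E$ is determined by $\sigma$ and the edges off $E$. Given these, $E$ is closed with probability at least $(1-p)^k$. So $(1-p)^k\bP^\xi(\cA\cap\cS_E)\le\bP^\xi(\cA\cap\cS)$, and we sum over $E$.
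\end{proof}

We will often apply this in a slab with sides at most $5L$, by closing all slab edges at some set of at most $2aL^{d-1}$ sites in one level. For fixed $a\in(0,\frac1{10})$ and large $L$, the factor in Lemma~\ref{lem:cut} is then at most
\begin{equation}\label{eq:cutcost}
\exp\big(Ca\log(1/a)L^{d-1}\big).
\end{equation}

\subsection{Coarse graining}\label{sub:cg}
A \emph{block} is a set $B_x=x+\Lambda_K$, and its \emph{double} is $x+\Lambda_{2K}$. The clusters of a block are those of the restriction of $\omega$ to it. We use the following known results.

\begin{theorem}\label{thm:inputs}
For every $\delta>0$ there are $l$ and $c>0$ such that the following hold for large $K$, for the random-cluster measure on $\Lambda_{2K}$ with any boundary condition.
\begin{enumerate}
\item[(a)] With probability at least $1-e^{-cK^{d-1}}$, the largest cluster of $\Lambda_K$ touches all its sides and has between $(m-\delta)|\Lambda_K|$ and $(m+\delta)|\Lambda_K|$ sites, while the other clusters of diameter greater than $l$ have at most $\delta|\Lambda_K|$ sites in total.
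\item[(b)] With probability at least $1-e^{-cK}$, at most one cluster of $\Lambda_K$ has diameter at least $K/2$.
\item[(c)] The law of the edges in $\Lambda_K$ is within total variation distance $e^{-cK}$ of their law under any other boundary condition.
\end{enumerate}
\end{theorem}

For $d\ge3$, parts (a) and (b) are due to Pisztora~\cite{Pis}. They hold for all $\beta>\beta_c$, with density $m$, by~\cite{Bod05,Bod06}. Part (c) is from~\cite{DGR}. For $d=2$, part (a) is in~\cite{CM}, and (b) and (c) follow from the exponential decay of dual connections.

\begin{definition}
Let $\delta\le\delta_0:=m/8$. A block $B$ is \emph{$\delta$-regular} if the event in (a) holds for it and, in addition, the spins in its clusters of diameter at most $l$ that touch no side of $B$ have a sum of absolute value at most $\delta|B|$. A block is \emph{good} if it is $\delta_0$-regular and the event in (b) holds for it. Otherwise it is \emph{bad}.
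\end{definition}

These events do not involve the signs of clusters meeting $\Gamma$, so they are defined under $\bP$. Only $O(lK^{d-1})$ sites lie in small clusters touching a side of $B$. So if $B$ is $\delta$-regular and its largest cluster has sign $s$, then
\begin{equation}\label{eq:blockmag}
\big|M(B)-sm|B|\big|\le4\delta|B| .
\end{equation}
In particular $M(B)$ has sign $s$, and $|M(B)|\ge m|B|/2$.

Consider $j$ blocks whose doubles are disjoint and contained in $V$, and condition on any edges outside the doubles. Then
\begin{equation}\label{eq:product}
\bP(\text{none is $\delta$-regular}\mid\cdot\,)\le e^{-cjK^{d-1}},\qquad\bP(\text{all are bad}\mid\cdot\,)\le e^{-cjK}.
\end{equation}
Indeed, failures of (a) or (b) are bounded one block at a time by Theorem~\ref{thm:inputs}. Given $\omega$, the conditions on the signs fail independently, each with probability at most $2e^{-cK^d}$ by Hoeffding's inequality. Summing over the $2^j$ ways to assign the two types of failure gives \eqref{eq:product}.

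From here until the end of Section~\ref{sub:interface}, all domains have sides at most $5L$, and $K=\lfloor L^{2/3}\rfloor$. For a rectangle $U\subset V$, let $k_\delta(U)$ be the largest number of $\delta$-irregular blocks whose doubles are disjoint and contained in $U$. A union bound over their centers gives, for $j>0$,
\begin{equation}\label{eq:ktail}
\bP\big(k_\delta(U)\ge j\mid\text{edges not contained in }U\big)\le e^{-c_\delta jK^{d-1}}.
\end{equation}
Let $\cR_\delta=\{k_\delta(V)\le(L/K)^{d-1}\log L\}$. By \eqref{eq:D} and \eqref{eq:ktail}, for every $\xi$,
\begin{equation}\label{eq:R}
\bP^\xi(\cR_\delta^c)\le\exp(-\tfrac12c_\delta L^{d-1}\log L).
\end{equation}
This is negligible compared with any quantity of the form $e^{-O(L^{d-1})}$. Finally, let
\[
X=\{x:\ x+\Lambda_{2K}\subset V,\ M(B_x)<0\}.
\]

\begin{lemma}\label{lem:volume}
On $\cR_\delta$, every rectangle $U\subset V$ satisfies
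\[
\big|S(U)-|X\cap U|\big|\le C\delta L^d\qquad\text{and}\qquad|\cC^-\cap U|\le S(U)+C\delta L^d .
\]
\end{lemma}

\begin{proof}
By maximality, the centers of the irregular blocks with doubles in $V$ are covered by $k_\delta(V)$ cubes of radius $4K$. So for all but $o(L^d)$ sites $x\in V$, the block $B_x$ is $\delta$-regular and its double lies in $V$. For a bounded function on $V$, replacing its value at each such $x$ by its average over $B_x$ changes its sum over $U$ by $o(L^d)$. Applied to $\sigma$, this and \eqref{eq:blockmag} give the first claim.

Suppose $B$ is regular and $M(B)>0$. A site of $\cC^-\cap B$ lies in a cluster of $B$ that touches a side and is not the largest. Hence $|\cC^-\cap B|\le2\delta|B|$. Averaging the indicator of $\cC^-$ gives $|\cC^-\cap U|\le|X\cap U|+C\delta L^d$, and the second claim follows.
\end{proof}

\begin{lemma}\label{lem:iso}
Fix $v>0$, and let $\delta$ be small in terms of $v$. Let $U\subset V$ be a rectangle with sides at least $L/2$. On $\cR_\delta$, if $vL^d\le S(U)\le|U|-vL^d$, then
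\[
k_{\delta_0}(U)\ge c\,v^{(d-1)/d}(L/K)^{d-1}.
\]
\end{lemma}

\begin{proof}
Let $U'=\{x:x+\Lambda_{2K}\subset U\}$ and $k=k_{\delta_0}(U)$. By Lemma~\ref{lem:volume}, both $U'\cap X$ and $U'\setminus X$ have at least $vL^d/2$ sites. If $x\in U'\cap X$ has a neighbor in $U'\setminus X$, then $|M(B_x)|\le2(2K+1)^{d-1}$, so $B_x$ is not $\delta_0$-regular. All such $x$ are therefore covered by $k$ cubes of radius $4K$.

If these cubes have total volume at least $vL^d/4$, the claim holds because $L/K\to\infty$. Otherwise, let $Y$ be the set of sites of $U'$ that lie in $X$ or in one of the cubes. Both $Y$ and $U'\setminus Y$ have at least $vL^d/4$ sites. Every edge between them leaves one of the cubes, so there are at most $CkK^{d-1}$ such edges. The edge-isoperimetric inequality in the rectangle $U'$, whose aspect ratio is bounded, gives the claim.
\end{proof}

\subsection{Random walls are neutral}\label{sub:neutral}
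Fix $\eta\in(0,\frac1{10})$. Let $H$ be a slab of height $h=\lfloor\eta L\rfloor$ whose base $\Gamma$ has sides in $[L/2,5L]$. Given $\xi\in\{\pm1\}^\Gamma$, write $\cD_H$ for the event $\cD$ of this slab. Let $\cS_H\subset\cD_H$ be the event that, in addition, no open path in the slab joins a minus site of $\Gamma$ to level $h$. Both events are decreasing.

\begin{definition}
The boundary condition $\xi$ is \emph{neutral} for $H$ if
\[
\phi(\cS_H)\ge e^{-C_1\eta L^{d-1}}\phi(\cD_H)
\]
for every random-cluster measure $\phi$ on the slab in which $\Gamma$ is wired, with arbitrary further wirings among the base, the top level and the lateral sides. Here $C_1=C_1(d,\beta)$ is fixed in the next proof.
\end{definition}

\begin{proposition}\label{prop:neutral}
There is $c=c(\eta)>0$ such that, for large $L$, a uniformly random $\xi$ is neutral for $H$ with probability at least $1-e^{-cL^{d-1}}$.
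\end{proposition}

We need the following decoupling estimate, which is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:decouple}
Let $\bP$ be the measure of the slab $H$. If $\mathcal I$ depends on the edges within levels $0,\dots,\lfloor h/2\rfloor$ and $\mathcal J$ depends on the edges within level $h$, then $\bP(\mathcal I\cap\mathcal J)\ge e^{-CL^{d-3/2}}\bP(\mathcal I)\bP(\mathcal J)$.
\end{lemma}

\begin{proof}[\textbf{Proof of Proposition~\ref{prop:neutral}}]
Let $\delta$ be small in terms of $\eta$. Let $\nu$ be the spin marginal of $\bP^\xi$ on the slab.

\emph{Step 1: no pattern of phases beats the constant one.}
Choose disjoint blocks $B^1,\dots,B^J$, with doubles in $H$, that cover all but $O(KL^{d-1})$ sites of $H$. Then $J=O(L^{d/3})=o(L^{d-1})$. For $s\in\{\pm1\}^J$ define
\[
\psi(\xi,s)=\log\nu\Big[\exp\Big(\frac1L\sum_is_iM(B^i)\Big)\Big].
\]
As a function of real $s$, the mixed second derivatives of $\psi$ are covariances of increasing functions, and so are non-negative by FKG. Thus $\psi$ is supermodular in $s$. Writing $\pm$ for the constant patterns, we obtain
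\[
\psi(\xi,s)+\psi(\xi,-s)\le\psi(\xi,+)+\psi(\xi,-).
\]
Since $\psi(\xi,-s)=\psi(-\xi,s)$, taking expectations gives $\EE\psi(\xi,s)\le\EE\psi(\xi,+)$. Flipping one boundary spin changes $\psi(\xi,s)-\psi(\xi,+)$ by at most $4\beta$. By McDiarmid's inequality and a union bound over the $2^J$ patterns, with probability at least $1-e^{-cL^{d-1}}$,
\begin{equation}\label{eq:pattern}
\max_s\psi(\xi,s)\le\psi(\xi,+)+\delta L^{d-1}.
\end{equation}
We show that \eqref{eq:pattern} implies neutrality.

\emph{Step 2: the plus phase fills the slab at small cost.}
On $\cR_\delta$ the irregular blocks among the $B^i$ have total volume $o(L^d)$. So $\sum_i|M(B^i)|\ge m|H|-C\delta L^d$ by \eqref{eq:blockmag}. Since $\bP^\xi(\cR_\delta)\ge\frac12$,
\[
\max_se^{\psi(\xi,s)}\ge2^{-J}\nu\Big[\exp\Big(\frac1L\sum_i|M(B^i)|\Big)\Big]\ge\exp\Big(\frac{m|H|}L-C\delta L^{d-1}\Big).
\]
With \eqref{eq:pattern}, this gives $\nu[e^{-2mS(H)/L}]\ge e^{-C\delta L^{d-1}}$. The event $\{S(H)>\sqrt\delta L^d\}$ contributes at most $e^{-2m\sqrt\delta L^{d-1}}$ to this expectation, which is negligible for small $\delta$. So is the contribution of $\cR_\delta^c$, by \eqref{eq:R}. On $\cR_\delta$ the integrand is at most $e^{C\delta L^{d-1}}$, by Lemma~\ref{lem:volume}. Therefore
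\[
\bP^\xi\big(\cR_\delta\cap\{S(H)\le\sqrt\delta L^d\}\big)\ge e^{-C\delta L^{d-1}}.
\]

\emph{Step 3: sealing off the minus boundary spins.}
On the last event, $|\cC^-|\le2\sqrt\delta L^d$ by Lemma~\ref{lem:volume}. So one of the levels $1,\dots,\lfloor h/2\rfloor$ contains at most $2aL^{d-1}$ sites of $\cC^-$, where $a=3\sqrt\delta/\eta$. Closing the edges at those sites produces the event $\cS'\subset\cS_H$ that no minus site of $\Gamma$ is joined to a plus site of $\Gamma$ or to level $\lfloor h/2\rfloor$. By Lemma~\ref{lem:cut} and \eqref{eq:cutcost}, for $\delta$ small enough,
\[
\bP(\cS')/\bP(\cD_H)=\bP^\xi(\cS')\ge e^{-\eta L^{d-1}}.
\]

\emph{Step 4: changing the boundary condition.}
Let $\phi^1$ be the measure in which the base, the top and the lateral sides are all wired together. Let $\mathcal J$ be the event that all edges within level $h$ are open. On the remaining edges, $\phi^1$ and $\bP(\cdot\mid\mathcal J)$ differ by at most $C\eta L^{d-1}$ wirings. The event $\cS'$ is decreasing and depends only on the edges within levels $0,\dots,\lfloor h/2\rfloor$. For any admissible $\phi$, Lemma~\ref{lem:decouple} and Step 3 give
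\[
\phi(\cS_H)\ge\phi^1(\cS')\ge e^{-C\eta L^{d-1}}\bP(\cS'\mid\mathcal J)\ge e^{-C_1\eta L^{d-1}}\bP(\cD_H),
\]
for a suitable $C_1$. Finally, $\bP(\cD_H)\ge\phi(\cD_H)$ because $\cD_H$ is decreasing.
\end{proof}

\subsection{Excluding interfaces}\label{sub:interface}
Let $V$ be a box with sides in $[L,5L]$, say $V=\prod_i[1,a_i]$, and let $h=\lfloor\eta L\rfloor$. Its \emph{core} is $V^\circ=\prod_i[h+1,a_i-h]$. For each face $f$, let $H_f$ be the slab between $f$ and the core. For example, the face $\{x_d=0\}$ has $H_f=\prod_{i<d}[h+1,a_i-h]\times[1,h]$, with its base in $f$. The slabs and the core are disjoint. We call $f$ \emph{neutral} if the boundary condition is neutral for $H_f$.

The next bound says that an interface in the core is unlikely, provided that the minus phase is scarce along every face not known to be neutral.

\begin{proposition}\label{prop:interface}
There are $c_2,C_2>0$, depending only on $d$ and $\beta$, such that the following holds for all $v,a,\eta\in(0,\frac1{10})$ and large $L$. Let $\xi$ be a boundary condition on $V$, and let $\mathcal W$ be a set of neutral faces. Let $\cE$ be the event that
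\[
vL^d\le S(V^\circ)\le|V^\circ|-vL^d\qquad\text{and}\qquad S(H_f)\le ahL^{d-1}\ \text{ for all }f\notin\mathcal W .
\]
Then
\[
\pi_V^\xi(\cE)\le\exp\Big(-\big(c_2v^{(d-1)/d}-C_2a\log(1/a)-C_2\eta\big)L^{d-1}\Big).
\]
\end{proposition}

\begin{proof}
Take $\delta$ small in terms of $v,a,\eta$. By \eqref{eq:R} it suffices to bound $\bP^\xi(\cE\cap\cR_\delta)$. By Lemma~\ref{lem:iso}, this event is contained in
\[
\cA=\{k_{\delta_0}(V^\circ)\ge cv^{(d-1)/d}(L/K)^{d-1}\}.
\]
On $\cE\cap\cR_\delta$, Lemma~\ref{lem:volume} shows that for each $f\notin\mathcal W$ some level of $H_f$ contains at most $2aL^{d-1}$ sites of $\cC^-$. Closing the edges of $H_f$ at those sites produces $\cS_{H_f}$. Since $\cD$ implies every $\cD_{H_f}$, the new configuration belongs to
\[
\cD'=\bigcap_{f\in\mathcal W}\cD_{H_f}\cap\bigcap_{f\notin\mathcal W}\cS_{H_f}.
\]
No edge of the core has been changed. Lemma~\ref{lem:cut} and \eqref{eq:cutcost} therefore give
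\begin{equation}\label{eq:three}
\bP^\xi(\cE\cap\cR_\delta)\le e^{Ca\log(1/a)L^{d-1}}\;\bP(\cA\mid\cD')\;\frac{\bP(\cD')}{\bP(\cD)}.
\end{equation}
The event $\cD'$ depends only on slab edges. So $\bP(\cA\mid\cD')\le\exp(-cv^{(d-1)/d}L^{d-1})$, by \eqref{eq:ktail} with $\delta=\delta_0$.

It remains to bound the last factor. For $f\in\mathcal W$, condition on the edges outside the slab $H_f$ and use neutrality to replace $\cD_{H_f}$ by $\cS_{H_f}$. Doing this for one face at a time gives
\[
\bP\Big(\bigcap_f\cS_{H_f}\Big)\ge e^{-2dC_1\eta L^{d-1}}\bP(\cD').
\]
Now close every edge that joins $V\setminus(V^\circ\cup\bigcup_fH_f)$ to a slab or to $\partial V$. There are at most $C\eta L^{d-1}$ such edges, and none is a slab edge. If they are closed and every $\cS_{H_f}$ holds, then each minus boundary site is either isolated or has its cluster confined to one slab, where it meets no plus boundary site. So $\cD$ holds. Hence $\bP(\cD)\ge e^{-C\eta L^{d-1}}\bP(\cD')$, and \eqref{eq:three} gives the claim.
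\end{proof}

We apply the proposition first to the whole cube, and then at all smaller scales.

\begin{corollary}\label{cor:global}
For every $v>0$ there is $c>0$ such that for large $n$, with $\PP$-probability at least $1-e^{-cn^{d-1}}$,
\[
\hp\big(S(U)>vn^d\text{ for some rectangle }U\subset\Lambda_n\big)\le e^{-cn^{d-1}}.
\]
\end{corollary}

\begin{proof}
We may assume that $v$ is small. Take $V=\Lambda_n$ and $L=n$, and choose $a,\eta,\delta$ small in terms of $v$. By Proposition~\ref{prop:neutral}, we may assume that all faces are neutral. Apply Proposition~\ref{prop:interface} with $v/4$ in place of $v$, together with \eqref{eq:R}. Outside an event of $\bP^\xi$-probability $e^{-c'n^{d-1}}$, the event $\cR_\delta$ holds, and either $S(V^\circ)<vn^d/4$ or $S(V^\circ)>|V^\circ|-vn^d/4$.

We have $|V\setminus V^\circ|\le C\eta n^d$. So the second case forces $M(\Lambda_n)<0$. In the first case, Lemma~\ref{lem:volume} gives $|X|\le vn^d/2$, and then $S(U)\le vn^d$ for all rectangles $U$. The probability in the statement is therefore at most $e^{-c'n^{d-1}}/\alpha_n$. By \eqref{eq:F} and McDiarmid's inequality, $F_n\ge-c'n^{d-1}/2$ except with $\PP$-probability $e^{-cn^{d-1}}$. In that case $\alpha_n\ge\frac12e^{-c'n^{d-1}/2}$.
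\end{proof}

\begin{corollary}\label{cor:step}
There are $\eps\in(0,\frac14)$, $c>0$ and $L_0$ such that the following holds for $L_0\le L\le n$ and $x\in\Lambda_n$. There is an event $\cG(x,L)$ of $\PP$-probability at least $1-e^{-cL^{d-1}}$, depending only on the spins of $\partial\Lambda_n\cap\partial U_{2L}(x)$, on which
\[
\pi^\zeta_{U_{2L}(x)}\Big(S(U_{2L}(x))\le\eps(2L)^d,\ \ S(U_L(x))>\eps L^d\Big)\le e^{-cL^{d-1}}
\]
for every $\zeta$ that agrees with $\xi$ on $\partial\Lambda_n$. If $\partial U_{2L}(x)\subset\Lambda_n$, then $\cG(x,L)$ always holds.
\end{corollary}

\begin{proof}
Put $v=\eps/2$ and $a=2^{d+2}\eps$. Since $\eps\log(1/\eps)=o(\eps^{(d-1)/d})$, we can fix $\eps$ small, and then $\eta$ small in terms of $\eps$, so that the bound in Proposition~\ref{prop:interface} is at most $e^{-cL^{d-1}}$.

For $0\le i\le\lfloor L/h\rfloor$, let $V_i=U_{L+ih}(x)$. These boxes have sides in $[L,5L]$, and each of their faces lies either in $\Lambda_n$ or in $\partial\Lambda_n$. Call faces of the second kind \emph{walls}. Let $\cG(x,L)$ be the event that all walls of all the $V_i$ are neutral. Proposition~\ref{prop:neutral} bounds its probability.

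Work in the box $U_{2L}(x)$, with $\delta$ small in terms of $\eps\eta$. Suppose that $\cR_\delta$ and the event in the statement both hold. By Lemma~\ref{lem:volume},
\[
|X|\le(2^d\eps+C\delta)L^d,\qquad|X\cap V_0|\ge(\eps-C\delta)L^d .
\]
So some $i\ge1$ has $|X\cap(V_i\setminus V_{i-1})|\le2^{d+1}\eps hL^{d-1}$. If $f$ is a face of $V_i$ that is not a wall, then $H_f\subset V_i\setminus V_{i-1}$, and Lemma~\ref{lem:volume} gives $S(H_f)\le ahL^{d-1}$. Since $|V_i\setminus V_i^\circ|\le C\eta L^d$, the same lemma gives
\[
vL^d\le S(V_i^\circ)\le2^{d+1}\eps L^d\le|V_i^\circ|-vL^d .
\]
Thus the event $\cE$ of Proposition~\ref{prop:interface} occurs in $V_i$, with $\mathcal W$ the set of walls. This event depends only on the spins in $V_i$. Conditionally on the spins outside $V_i$, it has probability at most $e^{-cL^{d-1}}$. Summing over $i$ and using \eqref{eq:R} completes the proof.
\end{proof}

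\subsection{From block magnetizations to single spins}\label{sub:micro}
The next statement is a form of WSM within a phase that holds for every boundary condition. Its content is that a thin minus cluster is unlikely to reach from the boundary to the center through blocks of positive magnetization.

\begin{proposition}\label{prop:micro}
Let $\ell$ be large and $K=\lfloor\ell^{1/(d+2)}\rfloor$. Let $\cN$ be the event that every block contained in $\Lambda_\ell$ has positive magnetization. For every $\zeta$,
\[
\pi^+_{\Lambda_\ell}[\sigma_0]-\pi^\zeta_{\Lambda_\ell}[\sigma_0]\le4\,\pi^\zeta_{\Lambda_\ell}(\cN^c)+e^{-cK}.
\]
\end{proposition}

\begin{proof}
We work under $\bP^\zeta$ in the box $\Lambda_\ell$. Let $j$ range over the positive multiples of $3$ with $(j+2)K\le\ell$. \emph{Layer} $j$ consists of the blocks $B_{Kz}$ with $z\in\Z^d$ and $|z|=j$. Let $b_j$ be the number of bad blocks in layer $j$, and let $t_j=b_3+b_6+\dots+b_{j-3}$. Let $\cO_j$ be the event that no minus boundary site is joined to a plus boundary site or to $\Lambda_{(j-1)K}$. Then $\cO_j\subset\cO_3\subset\cD$, and $\cO_j$ is determined by the edges not contained in $\Lambda_{(j-1)K}$.

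Suppose that $\cN$ holds, and let $x\in\cC^-$ have $|x|=jK$. Then $x$ is within distance $K/2$ of the center of a block in layer $j$. Its cluster in that block is minus and has diameter at least $K/2$. In a good block of positive magnetization, the only such large cluster is plus. So the block is bad. It follows that closing all edges at the sites of $\{|x|=jK\}$ that lie in bad blocks of layer $j$ produces $\cO_j$. This closes at most $CK^{d-1}b_j$ edges.

In particular, on $\cN\setminus\cO_3$ every $b_j$ is at least $1$. We claim that then $b_j\le K^{-d}t_j$ for some $j\ge6$. Otherwise $t_{j+3}\ge(1+K^{-d})t_j$ for all $j\ge6$. The last $t_j$ would then be at least $\exp(c\ell/K^{d+1})\ge e^{cK}$, which exceeds the number of blocks.

Fix $j$ and $t\ge1$. Apply Lemma~\ref{lem:cut} with $\cA=\{t_j=t\}$, using the cuts that correspond to at most $K^{-d}t$ blocks of layer $j$. There are at most $(C\ell^d)^{t/K^d}\le e^t$ such cuts, each with at most $t$ edges. Since $\cO_j\subset\cD$, we obtain
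\[
\bP^\zeta\big(\cN,\ t_j=t,\ b_j\le K^{-d}t\big)\le e^{Ct}\,\bP(t_j=t\mid\cO_j)\le e^{Ct}(C\ell^d)^te^{-cKt}.
\]
The last step uses \eqref{eq:product}. The blocks counted by $t_j$ have their doubles in $\Lambda_{(j-1)K}$, and among any $t$ of them at least $5^{-d}t$ have disjoint doubles. Summing over $j$ and $t$ gives
\begin{equation}\label{eq:O}
\bP^\zeta(\cO_3^c)\le\bP^\zeta(\cN^c)+e^{-cK}.
\end{equation}

Let $\mathcal J$ be the event that $0$ is connected to a side of $\Lambda_K$. Given $\cO_3$, the measure $\bP^\zeta$ coincides with $\bP(\cdot\mid\cO_3)$. So the edges in $\Lambda_{2K}$ follow a mixture of random-cluster measures. By Theorem~\ref{thm:inputs}(c),
\[
\bP^\zeta(\mathcal J\mid\cO_3)\ge\bP(\mathcal J)-e^{-cK}\ge\bP(0\leftrightarrow\partial\Lambda_\ell)-e^{-cK}=\pi^+_{\Lambda_\ell}[\sigma_0]-e^{-cK}.
\]
By \eqref{eq:product}, the block $\Lambda_K$ is bad with conditional probability at most $e^{-cK}$. On $\cO_3\setminus\mathcal J$, the spin $\sigma_0$ is uniform given $\omega$. On $\mathcal J\cap\cN$, it equals $+1$ whenever $\Lambda_K$ is good. Hence
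\[
\pi^\zeta_{\Lambda_\ell}[\sigma_0]\ge\bP^\zeta(\mathcal J\mid\cO_3)-2\bP^\zeta(\cO_3^c)-2\bP^\zeta(\cN^c)-2e^{-cK}.
\]
Together with \eqref{eq:O}, this proves the proposition.
\end{proof}

\subsection{Proof of WSM within a phase}\label{sub:proof}

\begin{proof}[\textbf{Proof of Proposition~\ref{prop:wsm}}]
Take $\eps$ from Corollary~\ref{cor:step}, and put $v=\eps(\rho/2)^d$. Let $\cG_n$ be the event that the conclusion of Corollary~\ref{cor:global} holds for both $\xi$ and $-\xi$. Let $\cG_{y,L}$ be the event that both $\xi$ and $-\xi$ belong to $\cG(y^*,L)$. These events have the required symmetry, range of dependence and probability. Fix $\xi\in\cG_n$.

Item (1) holds because $S(\Lambda_n)\le vn^d$ implies $M(\Lambda_n)>m|\Lambda_n|/2$. In particular, Observation~\ref{obs:gibbs} is now available for all subsets of cubes of radius $2\rho n$.

Let $x\in\Lambda_n$ and $L_0\le L\le\rho n/2$, and suppose that $\xi\in\cG(x,2^jL)$ for all $j\ge0$ with $2^jL\le\rho n/2$. Let $L_*$ be the first of $2L,4L,\dots$ to exceed $\rho n/2$. Then $vn^d\le\eps L_*^d$. So if $S(U_L(x))>\eps L^d$, then either $S(U_{L_*}(x))>vn^d$, or the event of Corollary~\ref{cor:step} occurs at one of the scales $L,2L,\dots,L_*/2$. Corollaries~\ref{cor:global} and~\ref{cor:step} and Observation~\ref{obs:gibbs} give, after increasing $L_0$,
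\begin{equation}\label{eq:descent}
\hp\big(S(U_L(x))>\eps L^d\big)\le\sum_{j\ge0}e^{-c(2^jL)^{d-1}}+C(\log n)e^{-cn^{d-1}}\le e^{-c'L^{d-1}}.
\end{equation}
Since $|U_L(x)|\ge L^d$ and $\eps<\frac14$, the complementary event implies $M(U_L(x))>m|U_L(x)|/2$. Taking $x=y^*$ proves item (3).

For item (2), let $\ell=\lfloor\rho n\rfloor$ and $K=\lfloor\ell^{1/(d+2)}\rfloor$. For $x\in\Lambda_{2\ell}$, none of the boxes used above has a wall, so \eqref{eq:descent} holds with $L=K$ and no further condition on $\xi$. Thus every block in $\Lambda_{2\ell}$ has positive magnetization, except with $\hp$-probability $e^{-cK}$. For $x\in\Lambda_\ell$, condition on the spins outside $x+\Lambda_\ell$, and apply Observation~\ref{obs:gibbs} and Proposition~\ref{prop:micro}. Averaging gives
\[
\hp[\sigma_x]\ge\pi^+_{x+\Lambda_\ell}[\sigma_x]-e^{-cK}\ge\pi^+_{\Lambda_{2\ell}}[\sigma_x]-e^{-cK}.
\]
By Observation~\ref{obs:gibbs} again, the marginal of $\hp$ on $\Lambda_{2\ell}$ is within total variation distance $e^{-cn^{d-1}}$ of a measure dominated by $\pi^+_{\Lambda_{2\ell}}$. So \eqref{eq:tv} gives $\|\hp-\pi^+_{\Lambda_{2\ell}}\|_{\Lambda_\ell}\le e^{-cK}$.

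It remains to compare $\pi^+_{\Lambda_{2\ell}}$ with $\pi^+$. The WSM theorem of~\cite{GS} states that, on $\Lambda_{r/2}$, the measure $\pi^+_{\Lambda_r}$ is within distance $Ce^{-r/C}$ of the Ising measure on any larger torus conditioned on non-negative magnetization. Apply this with $r=2\ell$ and with a larger radius $r'$ on a common torus, and let $r'\to\infty$. We obtain $\|\pi^+_{\Lambda_{2\ell}}-\pi^+\|_{\Lambda_\ell}\le Ce^{-\ell/C}$, and item (2) follows.
\end{proof}

\appendix
\section{Deferred proofs}\label{app}

\subsection{Decoupling across a slab}

\begin{proof}[\textbf{Proof of Lemma~\ref{lem:decouple}}]
In this proof blocks have radius $K=\lfloor L^{1/4}\rfloor$. Let $j_0=\lfloor3h/4\rfloor$, and let $T$ be the set of edges within levels $j_0-K,\dots,j_0+K$. Consider the blocks centered at the points $x\in K\Z^{d-1}\times\{j_0\}$ with $x+\Lambda_{4K}\subset H$. Let $T'\subset T$ be the set of their edges. Then $u:=|T\setminus T'|\le CK^2L^{d-2}$.

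Call a configuration $s$ on $T'$ \emph{nice} if each of these blocks has a cluster touching all its sides and no other cluster of diameter at least $K/2$. Let $\bar s$ be the extension of $s$ by closed edges on $T\setminus T'$. If $s$ is nice, the large clusters of neighboring blocks are connected through their overlap. Any path of $\bar s$ from level $j_0-K$ to level $j_0+K$ has a piece of diameter at least $K/2$ in one block. So exactly one cluster of $\bar s$ meets both levels. After the clusters of $\bar s$ are contracted, the parts of the slab below and above $T$ share a single vertex. They are therefore independent given $\bar s$.

We may assume that $\mathcal I$ and $\mathcal J$ have positive probability. Then
\[
\frac{\bP(\mathcal I\cap\mathcal J)}{\bP(\mathcal I)\bP(\mathcal J)}\ge\sum_{s\text{ nice}}\frac{\bP(\bar s\mid\mathcal I)\,\bP(\bar s\mid\mathcal J)}{\bP(\bar s)}\ge(1-p)^{2u}\Big(\sum_{s\text{ nice}}\min\{\bP(s\mid\mathcal I),\bP(s\mid\mathcal J)\}\Big)^2 .
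\]
The second step uses $\bP(\bar s\mid\cdot\,)\ge(1-p)^u\bP(s\mid\cdot\,)$ and the Cauchy--Schwarz inequality.

Both conditional laws on $T'$ lie stochastically between the two laws obtained by closing, or by opening, all edges on which $\mathcal I$ and $\mathcal J$ may depend. By Theorem~\ref{thm:inputs}(c), these two laws have single-edge marginals within $e^{-cK}$ of each other. A monotone coupling shows that $\bP(\cdot\mid\mathcal I)$ and $\bP(\cdot\mid\mathcal J)$ are within $o(1)$ in total variation on $T'$. By parts (a) and (b), both give probability $1-o(1)$ to nice configurations. So the last sum is $1-o(1)$.
\end{proof}

\subsection{Wetting of a plus wall}

\begin{proof}[\textbf{Proof of Lemma~\ref{lem:wet}}]
By monotonicity, the difference defining $w_R$ decreases when the rectangle is enlarged. Let $w=\lim_Rw_R$. Consider $[-R,R]^{d-1}\times[1,k]$, with plus spins on the bottom face and a field $t\ge0$ on level $1$. Let $Z^\pm_k(t)$ be the partition functions with $\pm$ spins on the other faces, and let $\Delta_x(t)\ge0$ be the difference between the corresponding means of $\sigma_x$. The function $G_k=\log(Z_k^+/Z_k^-)$ satisfies $G_k'(t)=\sum_{x\in\text{level }1}\Delta_x(t)$.

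Letting $t\to\infty$ freezes level $1$, so $G_k(\infty)=G_{k-1}(0)+O(R^{d-2})$. Also $|G_k(0)|\le CR^{d-1}$ for $k\le2R$. Hence some $k\in(R,2R]$ has $G_{k-1}(0)-G_k(0)\le CR^{d-2}$. For this $k$,
\begin{equation}\label{eq:wetint}
\int_0^1\sum_{x\in\text{level }1}\Delta_x(t)\,dt\le G_k(\infty)-G_k(0)\le CR^{d-2}.
\end{equation}

View the boundary spins as external fields. The fields $g^\pm$ of the two systems satisfy $g^+\ge|g^-|$. For independent samples $\sigma,\sigma'$ from two such systems, Lebowitz's inequality~\cite{Leb,FP} states that $\mathrm{Cov}(\sigma_x+\sigma'_x,\sigma_z-\sigma'_z)\le0$. Summing over $x$ in level $1$ shows that each $\Delta_z(t)$ is non-increasing in $t$.

Let $x$ be in level $1$, and let $z$ be its neighbor in level $2$. At $t=\infty$ the site $z$ is adjacent to a plus bottom face, so $\Delta_z(\infty)\ge w$. By \eqref{eq:propagate}, $\Delta_x(t)\ge c_*\Delta_z(t)\ge c_*w$ for $t\in[0,1]$. Now \eqref{eq:wetint} gives $w\le C/R$ for every $R$, so $w=0$.
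\end{proof}

\end{document}
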